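# Convergence of the $q$-Whittaker growth model at fixed $q$ to an inhomogeneous Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $q$-Whittaker surface growth model with packed initial condition, for fixed $q\in(0,1)$ and with level and time of the same order. We find the limit shape and prove that the fluctuations along space-like paths converge to a Gaussian free field. Its stiffness is not constant and is given by an explicit integral equation. The proof rests on a monotonicity theorem for $q$-Whittaker polynomials in the dominance order. This monotonicity forces certain exact likelihood ratios to become exponentials of linear statistics, and the resulting Cameron–Martin formula identifies the limit.

*Keywords:* Surface growth models; anisotropic KPZ class; Gaussian free field; stochastic monotonicity.

## 1 Introduction

This paper concerns the $q$-Whittaker growth model of Borodin and Corwin [BC]. Fix $q\in(0,1)$. The particles $\lambda^{(m)}_i$, $1\le i\le m$, all start at $0$. The particle $\lambda_i^{(m)}$ jumps by $+1$ at rate
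$$\frac{\big(1-q^{\lambda^{(m-1)}_{i-1}-\lambda^{(m)}_i}\big)\big(1-q^{\lambda^{(m)}_i-\lambda^{(m)}_{i+1}+1}\big)}{1-q^{\lambda^{(m)}_i-\lambda^{(m-1)}_i+1}},$$
where factors involving nonexistent particles are omitted. It carries along the maximal string $\lambda_i^{(m)}=\lambda_i^{(m+1)}=\cdots$. The array encodes a growing surface, for which Wolf's conjecture [W] predicts Gaussian, logarithmically correlated fluctuations.

For $q=0$ the model is determinantal, and Borodin and Ferrari [BF] proved convergence to the Gaussian free field along space-like paths. Borodin, Corwin and Ferrari [BCF] first let $q\to1$, which produces linear SDEs, and then computed the large-scale covariances. Chen [Ch] proved process-level convergence for those SDEs. The analogue of [BF] for fixed $q\in(0,1)$ was left open in [BCF, Section 1.2]. Free field limits for other non-determinantal surfaces include Macdonald plane partitions with parameters tending to $1$ [A], and translation-invariant states of interacting dimers [GMT] and of the six-vertex model [DKLM].

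Our main result treats every fixed $q$. The precise statements are Theorems 3.3 and 4.1.

**Theorem (Informal version).** *There are explicit functions $y,\rho,Z$ and an explicit map $\Omega=(\sigma,\beta)$ into $\mathbb R\times(0,\pi]$ such that $N^{-1}\lambda^{(Nn)}_{N\xi}(Nt)\to y(\xi,n,t)$. Jointly along space-like paths, and in particular at a fixed time,*
$$\lambda^{(Nn)}_{N\xi}(Nt)-\mathbb E\lambda^{(Nn)}_{N\xi}(Nt)\longrightarrow \rho(\beta)^{-1}\,\mathfrak h\big(\Omega(\xi,n,t)\big)$$
*as distributions in $\xi$. Here $\mathfrak h$ is the Gaussian free field on $\mathbb R\times(0,\pi)$ with zero boundary values and Dirichlet form $\pi\int Z(\beta)^{-2}|\nabla\mathfrak h|^2$.*

For $q=0$ one has $Z\equiv1$, whereas $Z$ is not constant for $q>0$. It is the dressed charge of a Lieb–Liniger type equation, as in the Bethe ansatz for $q$-bosons [BIK]. Free fields with such a variable stiffness are predicted for inhomogeneous interacting systems in [BD, GBDJ]. We do not treat time-like separations, and so make no claim about a stochastic heat equation along characteristics. The fluctuation theorem also omits the single ratio $n=(1-q)t$.

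The proof has three parts. First, inserting one discrete step into the dynamics changes the law by an explicit likelihood ratio, and we show that this ratio is monotone in the partial sums $\lambda_1+\dots+\lambda_k$. The underlying Theorem 2.3 extends the Schur case of Bufetov and Gorin [BG], who also conjectured Hall–Littlewood generalizations. Second, the inserted step translates the fluctuation field by a deterministic function. We compute it by bounding transfer matrices with a divergence-free system of weights; a related use of divergence-free fields appears in [BO]. Third, monotonicity and these translations force the logarithm of the ratio to be asymptotically linear.

**Organization.** Section 2 proves the monotonicity. Section 3 proves the laws of large numbers. Section 4 identifies the limit, and Section 5 proves tightness. Section 6 collects the analytic properties of the limiting field.

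**Conventions.** Constants $C$ may change from line to line and do not depend on $N$. Integer parts are omitted. We write $(q)_u=\prod_{j=1}^u(1-q^j)$, with $1/(q)_u=0$ for $u<0$, and $c_k=(1-q^k)^{-1}$ for $k\geq1$.

## 2 The $q$-Whittaker process

### 2.1 Connections to $q$-Whittaker polynomials

For a partition $\lambda$, put $g_i=\lambda_i-\lambda_{i+1}$, $G_k=\lambda_1+\dots+\lambda_k$ and $b_\lambda=\prod_i(q)_{g_i}^{-1}$. A signature is a nonincreasing vector in $\mathbb Z^m$, and for it $\bar b_\lambda=\prod_{i<m}(q)_{g_i}^{-1}$. For a pair $\kappa,\lambda$, put $u_i=\lambda_i-\kappa_i$ and $v_i=\kappa_i-\lambda_{i+1}$.

We use the following facts from [M, Chapter VI] and [BC, Chapters 2–3]. The $q$-Whittaker functions satisfy $Q_{\lambda/\kappa}=(b_\lambda/b_\kappa)P_{\lambda/\kappa}$ and
$$P_{\lambda/\kappa}(a)=a^{|\lambda|-|\kappa|}\prod_i\frac{(q)_{g_i(\lambda)}}{(q)_{u_i}(q)_{v_i}},\qquad \mathsf e_rP_\lambda=\sum_{|I|=r}\ \prod_{1<i\in I,\ i-1\notin I}(1-q^{g_{i-1}})\,P_{\lambda+e_I}.\tag{2.1}$$
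Here $\mathsf e_r$ is the elementary symmetric polynomial and $e_I=\sum_{i\in I}e_i$.

The Cauchy kernel $\Pi$ is multiplicative in both arguments. For the Plancherel specialization $[T]$ and for a variable $\alpha$,
$$\Pi(a;[T])=e^{aT},\qquad \log\Pi(a;\alpha)=\sum_kc_k(a\alpha)^k/k.$$
Let $\mathbb M(A,B)$ be the law $P_\lambda(A)Q_\lambda(B)/\Pi(A;B)$. A **$P$-strip** with parameter $a$ and a **$Q$-strip** with parameter $\alpha$ are the transitions $\kappa\to\lambda$ with respective probabilities
$$\frac{P_{\lambda/\kappa}(a)Q_\lambda(B)}{\Pi(a;B)Q_\kappa(B)},\qquad \frac{Q_{\lambda/\kappa}(\alpha)P_\lambda(A)}{\Pi(A;\alpha)P_\kappa(A)}.$$
They map $\mathbb M(A,B)$ to $\mathbb M(A\cup a,B)$ and $\mathbb M(A,B\cup\alpha)$. Whatever $\kappa$ is, the number of added boxes has generating function $\Pi(az;B)/\Pi(a;B)$, respectively $\Pi(A;\alpha z)/\Pi(A;\alpha)$.

Level $m$ of the growth model has law $\mathbb M(1^m,[T])$ at time $T$. It is a Markov process with jump rates $(1-q^{g_{i-1}})P_{\lambda+e_i}(1^m)/P_\lambda(1^m)$, which sum to $m$. Given its history, the lower levels are obtained from its present state by the links $P_{\lambda/\kappa}(1)P_\kappa(1^{m-1})/P_\lambda(1^m)$. The lower levels evolve autonomously. Hence, when the level decreases and time increases, we see a Markov chain composed of links and time evolutions. These kernels commute with $Q$-strips.

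Finally, the moment formula in [BCF, Section 2.4] reads
$$\mathbb E q^{-\lambda_1}=\frac1{2\pi\mathrm i}\oint\prod_{a\in A}\frac z{z-a}\,\frac{\Pi(z/q;B)}{\Pi(z;B)}\frac{dz}z,$$
with a contour around $A$ that excludes the other singularities. Suppose that $A$ consists of $O(N)$ variables in $[1,2]$, and $B$ of $[Nt]$ and $O(N)$ variables at most $q/3$. The integral is then at most $e^{CN}$. So, for a constant $K$,
$$\mathbb P(\lambda_1\le KN)\to1.\tag{2.2}$$

### 2.2 Representation by a Laplace transform

The next identity is a form of Cherednik's Gaussian formula [C].

**Proposition 2.1.** *For $x\in(0,\infty)^m$ and signatures $\lambda$,*
$$P_\lambda(x)=C(x)\sum_\mu q^{\|\lambda-\mu\|_2^2/2}\,\bar b_\mu P_\mu(x).$$

*Proof.* The Pieri rules in (2.1) determine $P_\lambda$ from $P_0$ by triangularity. It suffices to check them for the sum. With $X_i=q^{\lambda_i}$ and $Y_i=q^{\mu_i}$, this amounts to
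$$\sum_{|I|=r}\prod_{i\in I}\frac{X_i}{Y_i}\prod_{1<i\in I,\,i-1\notin I}\Big(1-\frac{X_{i-1}}{X_i}\Big)=\sum_{|I|=r}\prod_{i\in I}\frac{X_i}{Y_i}\prod_{m>i\in I,\,i+1\notin I}\Big(1-\frac{Y_i}{Y_{i+1}}\Big).$$
Both sides expand into the sum over collections of $r$ disjoint blocks. A block is either $\{i\}$, of weight $X_i/Y_i$, or $\{i-1,i\}$, of weight $-X_{i-1}/Y_i$. ∎

A function $f\ge0$ is MTP$_2$ if $f(\lambda\vee\mu)f(\lambda\wedge\mu)\ge f(\lambda)f(\mu)$. Products and marginals preserve this property. An MTP$_2$ law is associated, and its conditional laws increase stochastically with the conditioned coordinates [KR].

**Corollary 2.2.** *Consider a specialization made of positive variables and a Plancherel part.*

(1°) *The function $\lambda\mapsto P_\lambda$ is MTP$_2$.*

(2°) *Put $\vartheta_k(\lambda)=q^{\lambda_k}P_{\lambda-e_k}/P_\lambda$. If $\lambda-2e_k$ and $\lambda-e_j$ are partitions and $P_\lambda>0$, then $\vartheta_k(\lambda-e_k)\ge\vartheta_k(\lambda-e_j)$.*

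*Proof.* By approximation, it suffices to consider $m$ variables.

(1°) The sequence $1/(q)_u$ is log-concave. So if $P$ is MTP$_2$ in $m-1$ variables, (2.1) shows that $\bar bP$ is MTP$_2$ in $m$ variables. Proposition 2.1 then gives the same for $P$.

(2°) Give $\mu$ the law proportional to the summand in Proposition 2.1. Then
$$\vartheta_k(\lambda-e_j)=q^{1/2}\,\mathbb Eq^{\mu_k+\mu_j}/\mathbb Eq^{\mu_j}.$$
Adding $1$ to every coordinate of $\mu$ multiplies its weight by a constant times the decreasing function $q^{|\mu|}$. By association given $\mu_k$, the function $\varphi(s)=\mathbb E[q^{\mu_j}\mid\mu_k=s]$ therefore satisfies $\varphi(s+1)\ge q\varphi(s)$. Under the law tilted by $q^{\mu_k}$, the variables $q^{\mu_k}$ and $q^{-\mu_k}\varphi(\mu_k)$ have nonpositive covariance. This is the assertion. ∎

By (1°) and (2.1), the laws $\mathbb M(A,B)$ are associated. So are the laws of both kinds of strips given $\kappa$. Moreover, the outcome of a strip increases stochastically with $\kappa$ and with the parameter.

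### 2.3 Monotonicity in the dominance order

Write $\lambda\unrhd\mu$ if $G_k(\lambda)\ge G_k(\mu)$ for all $k$. The **down chain** moves from $\lambda$ to $\lambda-e_i$ with probability
$$(1-q^{g_i})P_{\lambda-e_i}([1])\big/\big(|\lambda|P_\lambda([1])\big).$$

**Theorem 2.3.** *Down chains started from $\lambda\unrhd\mu$, with $|\lambda|=|\mu|$, can be coupled so that the order is preserved.*

*Proof.* Conjugation reverses the order, so we work with the column lengths $\gamma=\lambda'$. Put
$$f(\gamma)=q^{-\sum_i\lambda_i(\lambda_i+1)/2}|\lambda|!\,P_\lambda([1]).$$
Extend $f$ symmetrically to all sequences, with value zero if an entry is negative. The chain lowers column $j$ with probability
$$w_j(\gamma)=(1-q)q^{-j}f(\gamma-e_j)/f(\gamma)$$
and then sorts the columns. Among partitions of a given size, the last ratio is proportional to $\vartheta_{\gamma_j}(\lambda)$.

Let $\tau_k(\gamma)=\sum_{j>k}w_j(\gamma)$. For unsorted $\gamma$, define $\tau_k$ after sorting only the entries with index greater than $k$. Expanding $f(\gamma-e_j)$ once more, for $j>k$, gives for a partition $\gamma$ of size at least two
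$$\tau_k(\gamma)=\sum_jw_j(\gamma)\,\tau_k(\gamma-e_j).\tag{2.3}$$

We also need a remark on sorting. Let $\eta,\gamma$ be partitions with $\eta\unrhd\gamma-e_j$. Then $\eta$ dominates the sorted sequence $\gamma-e_l$, where $l$ is the last index with $\gamma_l=\gamma_j$. Otherwise there is a first $r\in[j,l)$ with $G_r(\eta)=G_r(\gamma)-1$. Then $\eta_{r+1}\le\eta_r<\gamma_j$, so $G_{r+1}(\eta)\le G_{r+1}(\gamma)-2$, which is impossible.

We prove by induction on the common size that
$$\gamma\unrhd\tilde\gamma,\quad G_k(\gamma)=G_k(\tilde\gamma)\quad\Longrightarrow\quad\tau_k(\gamma)\ge\tau_k(\tilde\gamma).\tag{2.4}$$
It suffices to treat $\tilde\gamma=\gamma-e_a+e_b$ with $a<b$ and $k\notin[a,b)$. Let $\delta$ be the maximum of $d_k=\tau_k(\tilde\gamma)-\tau_k(\gamma)$ over all such pairs of the given size and all such $k$. Suppose $\delta>0$, and take a maximizer with the smallest $k$. Then $k\ge1$ and $\gamma_{k+1}\ge1$.

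**Step 1.** We examine ties at $k$. Suppose $\tilde\gamma_k=\tilde\gamma_{k+1}$. Then $a,b\notin\{k,k+1\}$, and $d_{k-1}-d_k=q(d_k-d_{k+1})\ge0$. This contradicts the choice of $k$.

Next suppose $\gamma_k=\gamma_{k+1}=h$ and $a=k+1$. The sequences $\tilde\gamma$ and $\gamma$ arise from $\gamma+e_b$ by lowering, respectively, a column of height $h$ and another column. Corollary 2.2 (2°) gives $w_k(\tilde\gamma)\ge w_k(\gamma)$, so again $d_{k-1}\ge d_k$.

Thus $\tilde\gamma$ has no tie at $k$, and $\gamma$ can have one only if $b=k$.

**Step 2.** Let $U$ be uniform on $[0,1]$. Let $j$ be the $U$-quantile of $w(\gamma)$, and $\tilde\jmath$ the $(U-\delta\bmod1)$-quantile of $w(\tilde\gamma)$. On $\{U>\delta\}$, the inequality $j\le l$ implies $\tilde\jmath\le l$ for all $l\notin[a,b)$, with equivalence for $l=k$. Hence $\gamma-e_j\unrhd\tilde\gamma-e_{\tilde\jmath}$, with equal $G_k$. We claim that, on this event,
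$$\tau_k(\gamma-e_j)\ge\tau_k(\tilde\gamma-e_{\tilde\jmath}).\tag{2.5}$$
This follows from the induction hypothesis and the sorting remark, unless sorting moves an entry across the cut at $k$.

By Step 1, the exception occurs only if $j=b=k$ and $\gamma_k=\gamma_{k+1}=h$. In that case $\gamma-e_a\unrhd\tilde\gamma-e_{\tilde\jmath}$ and $\gamma_a\geq h+2$. By induction it is enough to show
$$\tau_k(\gamma-e_k)\ge\tau_k(\gamma-e_a).$$
Let $l$ be the last index with $\gamma_l=h$. The terms with indices in $(k,l]$ compare as required by Corollary 2.2 (2°). The remaining terms sum to $\tau_l(\gamma-e_l)$ and $\tau_l(\gamma-e_a)$, and these compare by induction. This proves (2.5).

**Step 3.** On $\{U\le\delta\}$ we have $j\le k$, so $\tau_k(\gamma-e_j)>0$, while $\tau_k(\tilde\gamma-e_{\tilde\jmath})\le1$. Now (2.3) and (2.5) give $d_k<\delta$, a contradiction.

This proves (2.4). The quantile coupling with $\delta=0$ then preserves the order. ∎

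**Corollary 2.4.** *Let $R_\alpha(\lambda)=Q_\lambda([T]\cup\alpha)/Q_\lambda([T])$. If $\lambda\unrhd\mu$, then $R_\alpha(\lambda)\ge R_\alpha(\mu)$, whether or not $|\lambda|=|\mu|$.*

*Proof.* The branching rule gives
$$R_\alpha(\lambda)=\sum_m\binom{|\lambda|}m\frac{Q_{(m)}(\alpha)}{Q_{(m)}([T])}\,\mathbb P_\lambda\big(\text{the down chain visits }(m)\big).$$
Since $(m)$ is maximal among partitions of size $m$, Theorem 2.3 settles equal sizes.

Next compare $\lambda$ with $\lambda+e_j$. Run each chain at total rate equal to its current size. By Corollary 2.2 (1°), the larger partition has the smaller rate in each row $i\ne j$. So the chains can be coupled to differ by at most one box, with the larger one moving alone, and merging with the smaller, at rate exactly $1$. They merge before the smaller leaves size $m$ with probability $1-m/(|\lambda|+1)$, independently of the states it visits. Since
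$$\binom{|\lambda|+1}m\Big(1-\frac m{|\lambda|+1}\Big)=\binom{|\lambda|}m,$$
we get $R_\alpha(\lambda+e_j)\ge R_\alpha(\lambda)$.

In general, the first $|\mu|$ boxes of $\lambda$, read by rows, form a partition that dominates $\mu$. ∎

## 3 Rescaled limit of the particle positions

### 3.1 The limit shape

Equip the circle with the measure $d\theta/2\pi$. Let $\mathsf C$ multiply $e^{\mathrm ik\theta}$ by $c_{|k|}$, with $c_0=1$. For $\beta\in[0,\pi]$, let $\varrho_\beta$ be the function supported on $[-\beta,\beta]$ such that $\mathsf C\varrho_\beta=1$ there. Define
$$Z(\beta)=\varrho_\beta(\beta),\qquad \rho(\beta)=\langle\varrho_\beta,1\rangle,\qquad s_k(\beta)=\pi k\langle\varrho_\beta,\cos k\theta\rangle.$$
A function of $(\sigma,\beta)\in\mathbb R\times(0,\pi)$ is called *harmonic* if $\operatorname{div}(Z^{-2}\nabla\,\cdot)$ annihilates it. Put
$$H=\sum_kc_ke^{-k|\sigma|}s_k(\beta),\qquad H_\infty=e^\sigma s_1(\beta),$$
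with $H$ extended to $\sigma=0$ by continuity. Lemmas 3.1 and 3.2 below are proved in Section 6.

**Lemma 3.1.** (1°) *We have $\varrho_\beta\ge0$ and $\mathsf C\varrho_\beta\le1$. The function $Z$ is positive and analytic, $Z(0)=Z(\pi)=1$, $Z'(0)<0$, and $\rho'=Z^2/\pi$.*

(2°) *There are functions $h_k$ with*
$$s_k'=kZ^2h_k,\qquad h_k'=-kZ^{-2}s_k,\qquad h_k(0)=1,\qquad h_k(\pi)=(-1)^k/c_k.$$
*The $s_k$ are uniformly bounded and vanish at $0$ and $\pi$. They form an orthogonal basis of $L^2(Z^{-2}d\beta)$, with squared norms $\pi/2c_k$.*

(3°) *The functions $H,H_\infty$ are positive and harmonic, and $\partial_\beta(H_\infty/H)>0$.*

The Dirichlet Green function of $-\operatorname{div}(Z^{-2}\nabla\,\cdot)$ is therefore
$$\mathcal G\big((\sigma,\beta),(\sigma',\beta')\big)=\sum_k\frac{c_k}{\pi k}e^{-k|\sigma-\sigma'|}s_k(\beta)s_k(\beta').\tag{3.1}$$

With $\sigma^-=\max(-\sigma,0)$, define
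$$E=\sum_k\frac{c_k}{\pi k^2}e^{-k|\sigma|}s_k+\sigma^-(1-\rho),\qquad E_\infty=H_\infty/\pi,\qquad \mathfrak m=-\partial_\sigma E.$$
Lemma 3.1 (2°) gives $1-\rho=2\sum_kc_ks_k/\pi k$. So the $\sigma$-derivatives of $E$ match at $\sigma=0$, and $E$ is harmonic, with $\pi\partial_\sigma^2E=H$ and $0\le\mathfrak m\le1-\rho$.

Using $\rho$ as a coordinate in place of $\beta$, put $\varpi=E-\rho\,\partial_\rho E$ and $\varpi_\infty=E_\infty-\rho\,\partial_\rho E_\infty$. Then
$$\partial_\beta\varpi=\rho Z^{-2}H,\qquad \partial_\beta\varpi_\infty=\rho Z^{-2}H_\infty,\qquad \varpi(-\sigma,\beta)=\varpi(\sigma,\beta)+\sigma.\tag{3.2}$$
The boundary values follow from Lemma 3.1 (2°):

| | $\varpi$ | $\varpi_\infty$ | $H_\infty/H$ |
|---|---|---|---|
| $\beta=0$ | $\sigma^-$ | $0$ | $e^\sigma/\sum_kkc_ke^{-k\lvert\sigma\rvert}$ |
| $\beta=\pi$ | $\log(1+e^{-\sigma})$ | $(1-q)e^\sigma$ | $(1-q)(1+e^\sigma)^2$ |

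Fix $n,t>0$, and put $D=tE_\infty-nE$ and $S=tH_\infty-nH$. The **slice** $\{S=0\}$ separates the *inner* region $\{S<0\}$ from the *outer* region $\{S>0\}$. By Lemma 3.1 (3°) and the table, it is a smooth graph over an interval $(\sigma_*,\sigma^*)$ with $\sigma^*>0$. Its right end lies on $\beta=0$. Its left end lies on $\beta=0$ if $n<(1-q)t$, and on $\beta=\pi$ if $n>(1-q)t$. We call these two cases **noncritical**. In the remaining case $\sigma_*=-\infty$.

Let
$$\Theta(\sigma)=\max_\beta(n\varpi-t\varpi_\infty),\qquad x=\partial_\sigma\partial_\rho D.$$
By (3.2), the maximizer $\beta(\sigma)$ is unique. It lies on the slice or equals $0$ or $\pi$. Moreover,
$$\xi(\sigma):=-\Theta'(\sigma)=\partial_\sigma D-\rho x,\qquad n\sigma^-\le\Theta\le n\log(1+e^{-\sigma}).$$
Harmonicity gives $\nabla x=Z^{-2}(\partial_\beta S,-\partial_\sigma S)$. Along the slice, with arc length $d\ell$ oriented by increasing $\sigma$, we get
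$$dx=Z^{-2}|\nabla S|\,d\ell,\qquad d\xi=-\rho\,dx.\tag{3.3}$$
The table shows that $\xi$ is also strictly decreasing where $\beta(\sigma)=\pi$. Hence each $\xi\in(0,n)$ determines a point
$$\Omega(\xi,n,t)=(\sigma,\beta),\qquad\beta>0,$$
which depends continuously on $(\xi,n,t)$. We call $\xi$ *liquid* if $\beta<\pi$ and *frozen* otherwise. From now on, $dx$ denotes the positive measure $d\xi/\rho$ on the liquid interval, identified with the slice.

Define, at the point $\Omega(\xi,n,t)$,
$$y=x+\xi,\qquad \Psi=\xi\sigma+\Theta(\sigma),\qquad \bar g=\frac{1-\rho}\rho,\quad\bar u=\frac{\mathfrak m}\rho,\quad\bar\jmath=\frac{E_\infty}\rho.$$
Differentiating the formula for $\xi$, and using the envelope theorem for $\Psi$, gives
$$dy=-\bar g\,d\xi+\bar u\,dn+\bar\jmath\,dt,\qquad d\Psi=\sigma\,d\xi+\varpi\,dn-\varpi_\infty\,dt.\tag{3.4}$$
The bounds on $\Theta$ show that $\Psi$ vanishes continuously at $\xi=0$ and $\xi=n$. We have $y=0$ at frozen points, and
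$$y(0)=\min_{z>1}\Big(tz+n\sum_kc_kz^{-k}\Big),\qquad y(n)=\max_{0\le z<1}\Big(tz-n\sum_kc_kz^k\Big).\tag{3.5}$$

For bounded $F$ on the slice, write $\mathcal G[F]=\int\mathcal G(\cdot,\Omega)F\,dx$. Fix $a_0\in(1,2\wedge e^{\sigma^*})$.

**Lemma 3.2.** *Let $(n,t)$ be noncritical.*

(1°) *We have $\mathcal G[1]=\min(tH_\infty,nH)$. Also, for $k\geq1$ and $a\in[1,a_0]$,*
$$\int e^{k\sigma}s_k\,dx=\pi kn,\qquad \int H(\sigma-\log a,\beta)\,dx=\pi ta.$$

(2°) *If $F$ is bounded and $\int F\,H(\sigma-\log a,\beta)\,dx=0$ for all $a\in[1,a_0]$, then $F=0$ a.e.*

(3°) *There are functions $F_k$, with $\|F_k\|_\infty\le C^k$, such that $\mathcal G[F_k]=e^{k\sigma}s_k$ on the closed inner region. Their span is dense in $L^2(E_\infty dx)$.*

By (1°), $\int\bar\jmath\,d\xi=n$. Integrating in $t$ gives the first identity below. The second follows by integrating Euler's relation $y=-\xi\bar g+n\bar u+t\bar\jmath$ in $\xi$:
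$$\int_0^ny\,d\xi=nt,\qquad \int\mathfrak m\,dx+y(n)=t.\tag{3.6}$$

**Theorem 3.3.** *For $n,t>0$ and $0<\xi<n$, we have $N^{-1}\lambda^{(Nn)}_{N\xi}(Nt)\to y(\xi,n,t)$ in probability.*

### 3.2 Bounds for transfer matrices

In $L$ variables $z_j=e^{\mathrm i\theta_j}$, the functions $\bar b_\lambda^{1/2}P_\lambda$ are orthonormal for a positive measure on the torus [M, VI.9]. We write multiplication operators in this basis.

**Lemma 3.4.** *Let $(V,E_V)$ be either $(\cos\theta,\ s_1/\pi)$ or $\big(\sum_kc_ke^{-k\sigma}k^{-1}\cos k\theta,\ E(\sigma,\cdot)\big)$, with $\sigma$ in a compact subset of $(0,\infty)$. Let $\phi$ be a unit vector supported on signatures whose entries lie in a fixed interval of length $M\le CL$. Then, uniformly,*
$$\Big\langle\phi,\sum_jV(\theta_j)\phi\Big\rangle\le(L+M)E_V(\beta)+o(L),\qquad\text{where }\rho(\beta)=\frac L{L+M}.$$

*Proof.* Translate the interval to $[R,M+R]$. Macdonald's involution sends $p_k$ to $(-1)^{k-1}p_k/c_k$, and $P_\lambda$ to the Hall–Littlewood function $Q_{\lambda'}$ [M, VI.5]. In $M+2R$ variables these functions are orthogonal on the torus, with squared norms proportional to
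$$\bar b_\lambda^{-1}(q)_{\lambda_L}/(q)_{M+2R-\lambda_1}=\bar b_\lambda^{-1}(1+O(q^R)).$$
Thus $\phi$ and its image define two one-particle intensity measures on the circle, of masses $L$ and $M+2R$. Their $k$th moments are $\langle\phi,p_k\phi\rangle$ and $(-1)^{k-1}c_k\langle\phi,p_k\phi\rangle+O(q^RL)$.

Divide by $L+M$, and take a subsequential limit with $1\ll R\ll L$. The first measure tends to some $\mu\ge0$ of mass $\rho(\beta)$. The second, rotated by $\pi$, tends to $1-\mathsf C\mu$. Hence $\mathsf C\mu\le1$. With Lemma 3.1 (1°), this yields
$$\langle\mathsf C\varrho_{\beta'},\mu\rangle\le\min(\rho(\beta'),\rho(\beta)),$$
with equality for $\mu=\varrho_\beta$.

Comparing Fourier coefficients, by Lemma 3.1 (2°), gives
$$V=\text{const}+\int_0^\pi\mathsf C\varrho_{\beta'}\,W(\beta')Z(\beta')^{-2}\,d\beta',$$
where $W=s_1$ or $W=H(\sigma,\cdot)$. Since $W\ge0$, we obtain $\langle V,\mu\rangle\le\langle V,\varrho_\beta\rangle=E_V(\beta)$. ∎

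We now work in $\ell^2$ over gap vectors. Let $\mathsf T(r,r')$ map the gaps of $\kappa$ to those of $\lambda$, with kernel
$$\sum(\bar b_\kappa\bar b_\lambda)^{-1/2}\prod_i\frac{e^{-r_iu_i-r_i'v_i}}{(q)_{u_i}(q)_{v_i}}.$$
The sum is over increments compatible with the two gap vectors. If $\lambda$ has $m$ rows and $\kappa$ has $m-1$, the increments are $u_1,v_1,\dots,u_{m-1},v_{m-1}$. If both have $m$ rows, $u_m$ is included. Also write $p_1=\sum_i\mathsf U_i$, where $\mathsf U_i$ adds a box to row $i$. By (2.1), $\|\mathsf U_i\|\le1$.

For positive $r,r'$, define
$$\Lambda(r,r')=\sup_\beta\frac{E(r-r',\beta)-r'(1-\rho)}\rho,\qquad \Lambda_\infty(\sigma,r)=\sup_\beta\frac{E_\infty(\sigma,\beta)-r(1-\rho)}\rho.$$
By (3.2), the maximizers are unique. They equal $\beta$ when $r'=\varpi(r-r',\beta)$, respectively $r=\varpi_\infty(\sigma,\beta)$. The function $\Lambda$ is nonnegative, symmetric, convex, nonincreasing and $C^1$. Its gradient at $(\varpi+\sigma,\varpi)$ is $-(\bar u,\bar g-\bar u)$.

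**Lemma 3.5.** *Let $m/N\to n$. Suppose that $r_i,r_i'\ge\eta>0$ and $\sigma_i\le C$, and that these sequences converge, as functions of $i/N$, locally uniformly on $(0,n)$ to continuous functions. Then*
$$\limsup\frac1N\log\|\mathsf T(r,r')\|\le\int_0^n\Lambda(r,r')\,d\xi,$$
$$\limsup\frac1N\sup_{\|\phi\|=1}\operatorname{Re}\Big\langle\phi,\sum_i(e^{\sigma_i}\mathsf U_i-r_ig_i)\phi\Big\rangle\le\int_0^n\Lambda_\infty(\sigma,r)\,d\xi.$$
*Without the convergence assumption, both expressions are at most $C(\eta)m/N$.*

*Proof.* Call every $L$th row a cut, and also every row within $\delta N$ of an end. Decompose $\mathsf T$ according to the values of $u_i,v_i$ at the cuts. Setting these values to zero relabels input and output injectively, and changes the $q$-factorials by a bounded factor per cut. The sum over the values costs $C(\eta)$ per cut. What remains is dominated entrywise by a tensor product of block operators, each with both end rows fixed.

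Within a block, decrease $r,r'$ slightly so that they are constant and $|r-r'|\ge\delta$. By reflection we may assume $r>r'$. The width $M$ of the block is conserved. By the Cauchy identity, the block is dominated by $e^{-r'M}$ times the compression of
$$\exp\sum_kc_ke^{-k(r-r')}p_k/k$$
to the signatures with the given end rows. All the $p_k$ add boxes, so this compression commutes with exponentiation.

The norm of an exponential is at most the exponential of the largest real part of the numerical range. Lemma 3.4 thus bounds the logarithm of the block norm by $L\Lambda(r,r')+o(L)$. Widths $M>CL$ contribute nothing, since $\|p_k\|\le L+1$. Let $N\to\infty$, then $L\to\infty$, then $\delta\to0$.

For the second bound, delete $\mathsf U_i$ at the cuts and apply Lemma 3.4 with $V=\cos\theta$. For the last assertion, make every row a cut. ∎

### 3.3 Proof of Theorem 3.3

**Step 1: an upper bound.** Put $\psi_m=\bar b^{1/2}P(1^m)$, and let $\phi_T=e^{Tp_1}\delta_0$ on $Nn$ rows. The gap vector at level $Nn$ and time $Nt$ has law $e^{-N^2nt}\phi_{Nt}\psi_{Nn}$. Introduce
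$$\Phi_{m,T}=\sum_{i<m}N\Psi(i/N,m/N,T/N)\,g_i=\sum_{i\le m}\sigma_i\lambda_i,$$
where the second equality defines $\sigma_i$. By (2.1),
$$e^{-\Phi_{m,Nt}}\psi_m=\mathsf T(r,r')\,e^{-\Phi_{m-1,Nt}}\psi_{m-1}.$$
Here $r_i,r_i'$ are the difference quotients of $\Psi$ in the directions $(1,1)$ and $(0,1)$ of the $(\xi,n)$-plane. By (3.4), they are nonnegative and converge to $\varpi+\sigma$ and $\varpi$. Similarly, $e^{\Phi_{Nn,T}}\phi_T$ evolves in $T$ with generator $\sum_i(e^{\sigma_i}\mathsf U_i-\varpi_\infty g_i)$.

On the event $\lambda_1\le KN$, all widths at lower levels and earlier times are at most $KN$. Adding $\eta$ to $r,r'$ and $\varpi_\infty$ therefore costs at most $e^{C\eta N^2}$. An initial time interval $[0,\delta N]$ contributes at most $\exp(N^2\delta ne^{\sigma^*})$, where $e^{\sigma^*}=O(\delta^{-1/2})$ at time $\delta$.

Apply Cauchy–Schwarz, Lemma 3.5 and the reverse Fatou lemma, and then let $\eta,\delta\to0$. The total weight of the event is at most $\exp(N^2(I+I_\infty)+o(N^2))$, where
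$$I=\int_0^n\!\!\int_0^{n'}\Lambda(\varpi+\sigma,\varpi)\,d\xi\,dn',\qquad I_\infty=\int_0^t\!\!\int_0^n(\bar\jmath-\bar g\varpi_\infty)\,d\xi\,dt'.$$

**Step 2: the bound is sharp.** We show that $I+I_\infty\le nt$. Since $|s_k|\le\min(\pi k\rho,C)$, the integrand of $I$ is at most $C+C\log(1+\bar g)$. It vanishes at frozen points, and $\int\bar g\,d\xi$ is bounded by (3.5). Hence $I=I(t)$ is finite and $I(0+)=0$.

Convexity of $\Lambda$ gives
$$I(t)-I(t')\le\iint(\partial_ny_t\,\partial_\xi-\partial_\xi y_t\,\partial_n)(\Psi_{t'}-\Psi_t)=\int_0^n\bar g_t(\Psi_{t'}-\Psi_t)\,d\xi.$$
For the equality, decompose $y_t$ into indicators of its level sets. Their boundaries are monotone curves from the top of the triangle $\{0<\xi<n'<n\}$ to its sides. Each $\Psi$ is monotone along these curves and vanishes on the sides.

Now sum over a fine partition of $[0,t]$ and use $\partial_t\Psi=-\varpi_\infty$. The function $\bar g_t$ is continuous in $L^1$, by (3.5) and Scheffé's lemma. We get $I\le\iint\bar g\varpi_\infty\,d\xi\,dt'$. Thus $I+I_\infty\le\iint\bar\jmath=nt$.

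**Step 3: perturbation.** In the bound for $\psi_{Nn}$ only, replace $\Psi$ by $\Psi+\delta\chi$, where $\chi$ is smooth with compact support in $\{0<\xi<n'\le n\}$. For small $\delta$ of either sign, differentiability of $\Lambda$ gives
$$\limsup N^{-2}\log\mathbb E\Big[e^{-\delta N\sum_i\chi(i/N,n)g_i};\ \lambda_1\le KN\Big]\le-\delta\int\chi\bar g\,d\xi+o(\delta).$$
Hence $N^{-1}\sum_i\chi(i/N,n)g_i\to\int\chi\bar g\,d\xi$ in probability. This determines the profile up to an additive constant. The constant is fixed by (2.2), (3.6) and $|\lambda|/N^2\to nt$. ∎

### 3.4 Laws of large numbers for strips

For $a\in[1,a_0]$ and small $\alpha>0$, define
$$M_a(\xi)=\int_0^\xi\mathfrak m(\sigma-\log a,\beta)\frac{d\xi'}\rho,\qquad \widetilde M_\alpha(\xi)=\int_0^\xi\mathfrak m(-\sigma-\log\alpha,\beta)\frac{d\xi'}\rho.$$

**Proposition 3.6.** *Let $(n,t)$ be noncritical, and start from $\mathbb M(1^{Nn},[Nt])$.*

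(1°) *Add finitely many $P$-strips with fixed parameters in $[1,a_0]$. For a strip with parameter $a$, we have $N^{-1}\sum_{i\le N\xi}u_i\to M_a(\xi)$, uniformly on $[0,n]$ in probability. Each new row has length $Ny(n)+o(N)$ in probability.*

(2°) *For one $Q$-strip with small parameter $\alpha$, the partial sums converge in the same sense to $\widetilde M_\alpha$.*

*Proof.* Let $\chi$ be smooth with compact support in $[0,n)$. Regard the strip in question as the first of $\varepsilon N$ strips with the same parameter. Steps 1 and 2 treat the average over these strips, and Step 3 passes to the first one.

We work on the event that (2.2) holds at the last strip, that the initial profile is $o(1)$-close to $y$ in $L^1$, and that at most $C\varepsilon N^2$ boxes are added. Its probability tends to one. On it, all intermediate profiles are $O(\varepsilon)+o(1)$-close to $y$ in $L^1$.

**Step 1: many $Q$-strips.** Give each strip the weight $\exp\sum_i\theta(i/N)u_i$, with $\theta=\log\alpha+\delta\chi<-\sigma^*$. Conjugate by $e^{\Phi_{Nn,Nt}}$, and put $w=\varpi(-\sigma-\theta,\beta)$. This function is continuous and vanishes at $0$ and $n$. Each strip operator becomes
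$$e^{\sum_iw(i/N)g_i}\,\mathsf T(w-\theta-\sigma_i,\ w).$$
On our event, the exponent of the first factor is $N\int w\bar g\,d\xi+o(N)$, as $N\to\infty$ and then $\varepsilon\to0$.

Apply Lemma 3.5 after adding $\eta$ to the weights in these strips, at cost $e^{C\eta\varepsilon N^2}$. Section 3.3 bounds all remaining factors. Divide the logarithm of the total weight, relative to $e^{N^2nt}$, by $\varepsilon N^2$. Its upper limit, as $N\to\infty$, $\varepsilon\to0$ and $\eta\to0$ in this order, is at most
$$\mathcal F(\theta)=\int E(-\sigma-\theta,\beta)\,dx.$$
By Lemma 3.2 (1°), $\mathcal F(\log\alpha)=n\log\Pi(1;\alpha)$, which is the exact normalization. The $\delta$-derivative of $\mathcal F$ at zero is $\int\chi\,d\widetilde M_\alpha$. The exponential Chebyshev inequality shows that the average of $N^{-1}\sum_i\chi(i/N)u_i$ over the strips converges to this number, in probability, as $N\to\infty$ and then $\varepsilon\to0$.

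**Step 2: many $P$-strips.** Apply Section 3.3 with $n+\varepsilon$ in place of $n$. On each of the top $\varepsilon N$ levels, insert the weight $\exp\sum_{i\le m}\theta(i/N)u_i$, with $\theta=\log a+\delta\chi$. The finitely many earlier strips change weights by at most $e^{CN}$.

On the slice $(n,t)$, put
$$w=\varpi(\sigma-\theta,\beta)-\varpi(\sigma,\beta).$$
By the table, $w$ is continuous, $w(0)=0$ and $w(n)=\log a$. Extend it as a constant beyond $n$. With $g_m=u_m=\lambda_m$, the operator at level $m$ becomes
$$e^{\sum_{i\le m}w(i/N)g_i}\,\mathsf T(r+w-\theta,\ r'+w).$$
Both arguments of $\mathsf T$ are at least $-o(1)$, uniformly, in the iterated limit. In the interior this follows from (3.2). Near $\xi=0$ it follows from $r_i\ge\sigma_i>\theta$, and near $\xi=n$ from $w\approx\theta\ge0$.

The argument of Step 1 now gives the bound
$$\mathcal F(\theta)=\int\big[E(\sigma-\theta,\beta)-E(\sigma,\beta)\big]dx+y(n)\log a.$$
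For constant $\theta=\log a$, we have $\mathcal F'(0)=t$ by (3.6), and $\mathcal F''(\theta)=te^\theta$ by Lemma 3.2 (1°). So $\mathcal F(\log a)=(a-1)t$, again the exact normalization. The average over the strips therefore converges to $\int\chi\,dM_a$.

**Step 3: one strip.** Consider consecutive strips $\kappa\to\lambda\to\mu$ with equal parameters. Given $\kappa,\mu$, the law of $\lambda$ is proportional to $P_{\lambda/\kappa}(1)P_{\mu/\lambda}(1)$. The symmetry of $P_{\mu/\kappa}$ in two variables gives $\mathbb E[|\lambda|\mid\kappa,\mu]=(|\kappa|+|\mu|)/2$.

By (2.1), this law lives on a product of intervals, and its only interactions are the factors $(q)_{\lambda_i-\lambda_{i+1}}\in[(q)_\infty,1]$. It is thus a Markov chain in $i$ with a uniform Doeblin condition. Truncating $\kappa,\mu$ to $k$ rows does not change the law of $\lambda_1,\dots,\lambda_{k-1}$ given $\lambda_k$. Couple the two chains, and apply the symmetry to the truncated one. For some $\zeta<1$, this gives
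$$\big|\mathbb E[G_k(\mu)-2G_k(\lambda)+G_k(\kappa)\mid\kappa,\mu]\big|\le C\sum_{i\le k}\zeta^{k-i}(\mu_i-\kappa_i).$$

Let $Y_j=\sum_i\chi(i/N)u_i$ for the $j$th strip, and let $\lambda^0$ be the partition before the first. Summation by parts yields
$$\mathbb E\big|\mathbb E[Y_{j+1}-Y_j\mid\lambda^0]\big|\le C.$$
So $\mathbb E[Y_1\mid\lambda^0]/N$ is within $C\varepsilon$, in $L^1$, of the conditional mean of the average treated above. That average is uniformly integrable, being bounded by a multiple of the normalized number of added boxes. Association gives $\operatorname{Var}(Y_1\mid\lambda^0)\le CN$. Hence $Y_1/N$ has the stated limit. The partial sums are monotone, so they converge locally uniformly on $[0,n)$.

**Step 4: the last rows.** In (2°), the total size divided by $N$ tends to $n\sum_kc_k\alpha^k=\widetilde M_\alpha(n)$. This gives uniform convergence on $[0,n]$.

In (1°), by interlacing and Theorem 3.3, it suffices to show that the last row has mean at least $Ny(n)-o(N)$. The last rows of the successive levels form a $q$-TASEP, with rates $a_m(1-q^{\text{gap}})$ and $a_m\geq 1$ [BC, Section 3.3]. This process is attractive. Compare it with the stationary version in which the first particle has rate $z<1$ and the gaps are independent with weights $z^g/(q)_g$. There every particle has speed $z$, and the mean gap is $\sum_kc_kz^k$. The required bound follows from (3.5). ∎

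## 4 Convergence to the Gaussian free field

For $f\in C[0,n]$, define
$$X^N_{n,t}(f)=\frac1N\sum_{i\le Nn}f(i/N)\big(\lambda_i^{(Nn)}(Nt)-\mathbb E\lambda_i^{(Nn)}(Nt)\big).$$

**Theorem 4.1.** *Let $(n_l,t_l)$, $1\le l\le r$, be noncritical, with $n_1\ge\dots\ge n_r$ and $t_1\le\dots\le t_r$. For continuous $f_l$, the variables $X^N_{n_l,t_l}(f_l)$ converge jointly in distribution to a centered Gaussian vector with covariance*
$$\frac1\pi\iint f_l(\xi)f_{l'}(\xi')\,\mathcal G\big(\Omega(\xi,n_l,t_l),\Omega(\xi',n_{l'},t_{l'})\big)\frac{d\xi}{\rho(\beta)}\frac{d\xi'}{\rho(\beta')}.\tag{4.1}$$

Let $\Xi^N(\xi)=N^{-1}(G_{N\xi}-\mathbb EG_{N\xi})$, linearly interpolated. Let $\mathscr C$ be the space of continuous functions on $[0,n]$ that vanish at $0$ and are constant on the frozen interval. By Proposition 5.1 below, $\Xi^N$ is tight, with limit points in $\mathscr C$.

### 4.1 Linearization of the likelihood ratios

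Take $T=Nt$ in the definition of $R_\alpha$. Put $d(\lambda,\mu)=N^{-1}\max_k|G_k(\lambda)-G_k(\mu)|$.

**Lemma 4.2.** *For each $K$ there are $\alpha_0,C$ such that the following hold for $\alpha\le\alpha_0$, uniformly over partitions with first row at most $KN$.*

(1°) *If $d(\lambda,\mu)\le K$, then $|\log R_\alpha(\lambda)-\log R_\alpha(\mu)|\le Cd(\lambda,\mu)+o(1)$.*

(2°) *A $P$-strip with parameter $a\le2$ increases $\log R_\alpha$ by $\log\Pi(a;\alpha)+o(1)$ in probability.*

*Proof.* Let $\mu^a(\lambda)$ and $\nu^a(\lambda)$ be the outcomes of $P$-strips from $\lambda$, with $B=[Nt]$ and $B=[Nt]\cup\alpha$ respectively. By definition,
$$\mathbb ER_\alpha(\mu^a)=\Pi(a;\alpha)R_\alpha(\lambda),\qquad \mathbb E\,R_\alpha(\nu^a)^{-1}=\big(\Pi(a;\alpha)R_\alpha(\lambda)\big)^{-1}.\tag{4.2}$$
For bounded $a$ with $a\alpha\le1/2$, both strips add $aNt+O(1)$ boxes on average, with variance $O(N)$. By association, every partial sum has variance $O(N)$. The partial sums of a strip are monotone in $k$, so they are uniformly within $o(N)$ of their means, in probability.

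(1°) By Corollary 2.4, it suffices to bound $R_\alpha(\lambda+me_1)/R_\alpha(\lambda)$ for $m\le KN$. Fix $\varepsilon\in(0,1)$, and put
$$\delta=2(m/N+\varepsilon)/t,\qquad J=\lceil2K/(t\delta)\rceil.$$
Interlacing gives $\mu_1^a\ge|\mu^a|-|\lambda|$. Hence $\mathbb E\mu_1^{J\delta}-\lambda_1\ge J\delta tN/2$. So there is $a\in\{0,\delta,\dots,(J-1)\delta\}$ with
$$\mathbb E\mu_1^{a+\delta}-\mathbb E\mu_1^a\ge m+\varepsilon N.$$
Here $a+\delta\le(4K+2)/t$, which determines $\alpha_0$.

Let $\nu=\nu^a(\lambda+me_1)$. Both $\nu$ and $\mu^{a+\delta}(\lambda)$ stochastically dominate $\mu^a(\lambda)$ coordinatewise, by Corollaries 2.2 and 2.4. Thus, for all $k\geq1$,
$$\mathbb EG_k(\nu)\le\mathbb EG_k(\mu^a)+m+O(1)\le\mathbb EG_k(\mu^{a+\delta})-\varepsilon N+O(1).$$
Sample $\nu$ and $\mu^{a+\delta}$ independently. With probability tending to one, $\mu^{a+\delta}\unrhd\nu$. Corollary 2.4 and (4.2) give
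$$1-o(1)\le\frac{\Pi(a+\delta;\alpha)R_\alpha(\lambda)}{\Pi(a;\alpha)R_\alpha(\lambda+me_1)}.$$
Letting $\varepsilon\to0$ proves (1°).

(2°) By the same domination, the mean partial sums of $\mu^a(\lambda)$ and $\nu^a(\lambda)$ differ by $O(1)$. Apply (1°) with a larger $K$. It shows that $\log R_\alpha(\mu^a)$ and $\log R_\alpha(\nu^a)$ concentrate at a common value. The two identities in (4.2) bound this value from above and below. ∎

Fix a noncritical $(n,t)$. Let $\ell_\alpha=\log\big(R_\alpha/\Pi(1^{Nn};\alpha)\big)$. This is the log-likelihood ratio of $\mathbb M'=\mathbb M(1^{Nn},[Nt]\cup\alpha)$ with respect to $\mathbb M=\mathbb M(1^{Nn},[Nt])$.

**Proposition 4.3.** *For small $\alpha$, the function $F^\alpha=\sum_kc_k\alpha^kF_k/k$ has a version of bounded variation. There are bounded constants $d_N$ such that, under $\mathbb M$,*
$$\ell_\alpha-\int F^\alpha\,d\Xi^N-d_N\to0\quad\text{in probability}.$$
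*Moreover, $e^{\ell_\alpha}$ is uniformly integrable.*

*Proof.* **Step 1.** Let $\mathscr H\subset\mathscr C$ be the additive group generated by $M_a-M_1$, $a\in[1,a_0]$. Its closure contains all real multiples of $\partial_aM_a$, since they are limits of integer multiples of $M_{a+\delta}-M_a$.

Every continuous functional on $\mathscr C$ has the form $\Delta\mapsto\int F\,d\Delta$, with $F$ of bounded variation. Its value at $a\partial_aM_a$ is $\pi^{-1}\int FH(\sigma-\log a,\beta)\,dx$. So $\mathscr H$ is dense in $\mathscr C$, by Lemma 3.2 (2°).

**Step 2.** Let $\lambda,\tilde\lambda$ have law $\mathbb M$. Add equally many $P$-strips to each, with parameters $a_j$ and $\tilde a_j$. Put
$$\Delta=\sum_j(M_{a_j}-M_{\tilde a_j}),\qquad L(\Delta)=\sum_j\log\frac{\Pi(a_j;\alpha)}{\Pi(\tilde a_j;\alpha)}.$$
By Proposition 3.6, the distance between the resulting partitions is $\|\Xi^N-\tilde\Xi^N+\Delta\|_\infty+o(1)$. On the event that this norm is at most $1$, Lemma 4.2 gives
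$$|\ell_\alpha(\lambda)-\ell_\alpha(\tilde\lambda)+L(\Delta)|\le C\|\Xi^N-\tilde\Xi^N+\Delta\|_\infty+o(1)\tag{4.3}$$
in probability.

First take $\tilde\lambda=\lambda$. Then (4.3) shows that $L$ is well defined on $\mathscr H$ and extends to a continuous linear functional $\int F\,d\Delta$. Differentiating $L(M_a-M_1)$ in $\log a$ gives
$$\frac1\pi\int FH(\sigma-\log a,\beta)\,dx=\sum_kc_k(a\alpha)^k.$$
The left side is $\partial_\beta\mathcal G[F](\log a,0)$. So $F^\alpha$ satisfies the same identity, and $F=F^\alpha$ by Lemma 3.2 (2°).

Next take $\lambda,\tilde\lambda$ independent. By tightness, finitely many $\Delta\in\mathscr H$ approximate $\tilde\Xi^N-\Xi^N$ to any given accuracy, outside an event of arbitrarily small probability. By (4.3), two independent copies of $\ell_\alpha-\int F^\alpha d\Xi^N$ differ by $o(1)$ in probability. This gives the constants $d_N$.

**Step 3.** A sample of $\mathbb M'$ is obtained by adding a $Q$-strip. By Lemma 4.2 (1°), this changes $\ell_\alpha$ by $O(1)$ in probability. Hence $\ell_\alpha-d_N$ is tight under both laws. Since $\mathbb M(\ell_\alpha>s)\le e^{-s}$ and $\mathbb M'(\ell_\alpha<-s)\le e^{-s}$, the $d_N$ are bounded. Thus $\ell_\alpha$ is tight under $\mathbb M'$, which gives the uniform integrability. ∎

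### 4.2 Identification of the limit

*Proof of Theorem 4.1.* Take a joint limit point $(\Xi_l)$, and put $X_l(f)=\int f\,d\Xi_l$. By Proposition 5.1, $X_l$ extends continuously to $L^2(E_\infty dx)$ and has exponential moments on bounded functions. Write $\mathcal K$ for the bilinear form (4.1).

Call a bounded function $F$ on the first slice *admissible* if tilting by $e^{X_1(F)}$ turns the law of the family $(X_l(f))_{l,f}$ into that of $(X_l(f)+\mathcal K(F,f))_{l,f}$. Admissible functions form an additive group, which is closed under uniform convergence.

Tilting the space-like Markov chain by $e^{\ell_\alpha}$ on its first slice only changes the initial law to $\mathbb M'$. The transition kernels commute with $Q$-strips. So the tilted and original chains can be coupled to differ by one $Q$-strip on every slice; this is the sequential coupling of [BF, Section 2].

By Proposition 3.6, the tilt translates each $\Xi_l$ by its function $\widetilde M_\alpha$. All slices lie in the closed inner region of the first one. There,
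$$\mathfrak m(-\sigma-\log\alpha,\beta)=\sum_k\frac{c_k\alpha^k}{\pi k}e^{k\sigma}s_k=\frac1\pi\mathcal G[F^\alpha].$$
With Proposition 4.3, this shows that $F^\alpha$ is admissible for all small $\alpha$.

Taking integer multiples as $\alpha\to0$ shows that all real multiples of $F_1$ are admissible. Subtracting the leading terms successively, we obtain the whole real span of the $F_k$.

Let $Y=\sum_lX_l(f_l)$. Differentiate the admissibility of $sF$ at $s=0$ to get
$$\mathbb E[X_1(F)e^{\mathrm iY}]=\mathrm i\sum_l\mathcal K(F,f_l)\,\mathbb Ee^{\mathrm iY}.\tag{4.4}$$
Both sides are continuous in $F\in L^2(E_\infty dx)$, because $|\mathcal G[f_l]|\le CE_\infty$ by Lemma 3.2 (1°). By Lemma 3.2 (3°), identity (4.4) holds for all such $F$.

This is a linear differential equation for the characteristic function in the direction $f_1$. It determines the joint law from the law on slices $2,\dots,r$. Induction on $r$ gives the Gaussian law with covariance (4.1). ∎

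## 5 Tightness of the rescaled process

**Proposition 5.1.** *The sequence $\Xi^N$ is tight in $C[0,n]$, and its limit points lie in $\mathscr C$. For continuous $f$,*
$$\limsup_N\mathbb EX^N_{n,t}(f)^2\le t\int f^2E_\infty\,dx,\qquad \limsup_N\mathbb Ee^{X^N_{n,t}(f)}\le e^{C\|f\|_\infty^2}.$$

*Proof.* **Step 1.** Let $\mathsf r_i$ be the jump rates of the level process. Their sum is constant, so
$$\partial_T^2\mathbb EG_k=\mathbb E\sum_{i\le k<j}\big[\mathsf r_j(\lambda)\mathsf r_i(\lambda+e_j)-\mathsf r_i(\lambda)\mathsf r_j(\lambda+e_i)\big].$$
Only $(i,j)=(k,k+1)$ contributes, and its contribution is nonpositive. Thus $\mathbb EG_k$ is concave in time, and its limit from Theorem 3.3 may be differentiated:
$$N^{-2}\operatorname{Cov}(G_{N\xi},|\lambda|)=N^{-2}T\partial_T\mathbb EG_{N\xi}\big|_{T=Nt}\to t\int_0^\xi\bar\jmath\,d\xi'.$$
The $\lambda_i$ are associated, so
$$\operatorname{Var}\Big(\sum_if_i\lambda_i\Big)\le\sum_if_i^2\operatorname{Cov}(\lambda_i,|\lambda|).$$
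This gives the first bound, and also constancy of the limit on the frozen interval.

For $f$ of one sign, association and Jensen's inequality bound $\mathbb Ee^{X^N(f)}$ by $\mathbb Ee^{\pm\|f\|_\infty X^N(1)}$. Since $|\lambda|$ is Poisson, the second bound follows, with Cauchy–Schwarz for general $f$.

**Step 2.** Partition $[0,n]$ into short intervals $I$, and let $S_I$ be the increments of $\Xi^N$. By Step 1, $\limsup_N\max_I\operatorname{Var}S_I$ tends to zero with the mesh. Association gives
$$\sum_I\log\mathbb Ee^{\pm\theta S_I}\le\log\mathbb Ee^{\pm\theta X^N(1)}\to\theta^2nt/2.$$
For $\theta>0$, we also have $\mathbb Ee^{\pm\theta S_I}\ge1+(e^{\theta\varepsilon}-1-\theta\varepsilon)\,\mathbb P(\pm S_I>\varepsilon)$. These probabilities become uniformly small. So, as $N\to\infty$ and then the mesh tends to zero,
$$\limsup\sum_I\mathbb P(|S_I|>\varepsilon)\le\frac{C\theta^2}{e^{\theta\varepsilon}-1-\theta\varepsilon}.$$
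The right side vanishes as $\theta\to\infty$.

For partial sums $S_1,\dots,S_m$ of centered associated variables, with $s^2=\operatorname{Var}S_m$, Newman and Wright [NW] proved
$$\mathbb P\big(\max_k|S_k|\ge x\big)\le2\,\mathbb P\big(|S_m|\ge x-\sqrt2\,s\big).$$
Applied on each $I$, this controls the modulus of continuity. ∎

## 6 The inhomogeneous Gaussian free field

*Proof of Lemma 3.1.* We follow Krein's classical method of differentiating in the endpoint. The operator $\mathsf C$ is positive definite, and $\mathsf C-1$ is convolution, with respect to $d\theta$, by an even analytic kernel $k_0$. Let $f^\beta$ be supported on $[-\beta,\beta]$ and solve $\mathsf Cf^\beta=f$ there. Put $R_\pm=(k_0(\cdot\mp\beta))^\beta$. Differentiating the equation gives
$$\partial_\beta f^\beta=-f^\beta(\beta)R_+-f^\beta(-\beta)R_-,\qquad \partial_\theta f^\beta=(f')^\beta+f^\beta(\beta)R_+-f^\beta(-\beta)R_-.$$
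Write $\mathcal Tf(\beta)=f^\beta(\beta)$. For $f,g$ both even (upper sign) or both odd (lower sign), it follows that
$$(\mathcal Tf)'=\mathcal T(f')\mp2R_-(\beta)\mathcal Tf,\qquad \partial_\beta\langle f,g^\beta\rangle=\pi^{-1}\,\mathcal Tf\,\mathcal Tg.\tag{6.1}$$

(1°) The function $Z=\mathcal T1$ solves $Z'=-2R_-(\beta)Z$, and $k_0(0)>0$. With (6.1), this gives the assertions on $Z$ and $\rho$.

For the signs, let $\mathsf K$ be convolution by the Poisson kernel, with multipliers $q^{|k|}$. Then $\mathsf C^{-1}=1-\mathsf K+\langle\cdot,1\rangle$. Let $\tau\ge0$ be the mean hitting time of the arc for the random walk with kernel $\mathsf K$. It vanishes on the arc and solves $(1-\mathsf K)\tau=1$ off it. Hence
$$\varrho_\beta=1-\frac{\mathsf C^{-1}\tau}{1+\langle\tau,1\rangle}.$$
On the arc this equals $(1+\mathsf K\tau)/(1+\langle\tau,1\rangle)>0$. The formula also gives $\mathsf C\varrho_\beta\le1$.

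(2°) By (6.1), $s_k=Z\,\mathcal T(\sin k\theta)$, and we may take $h_k=\mathcal T(\cos k\theta)/Z$. This gives the differential equations, the boundary values and the uniform bound. Integrating (6.1) over $[0,\pi]$ gives the orthogonality and the norms.

The $s_k$ are thus Dirichlet eigenfunctions of a regular Sturm–Liouville problem, with eigenvalues $k^2$. The $j$th eigenvalue of this problem is $j^2+O(1)$, so there are no others.

(3°) The ground state $s_1$ is positive. The function $H=\pi\partial_\sigma^2E$ is harmonic, as noted in Section 3.1. Let $\mathsf p_\tau$ be the Dirichlet heat kernel of the Sturm–Liouville problem. Its eigenfunction expansion shows that $H(\sigma,\beta)$ is a positive mixture over $\tau$ of the functions $\partial_1\mathsf p_\tau(0,\beta)>0$.

The kernel $\mathsf p_\tau$ is totally positive of order two [KM]. So $\mathsf p_\tau(\beta',\beta)/\partial_1\mathsf p_\tau(0,\beta)$ is nondecreasing in $\beta$. Integration against $s_1(\beta')Z(\beta')^{-2}d\beta'$ shows that $\partial_1\mathsf p_\tau(0,\beta)/s_1(\beta)$ is nonincreasing. Therefore $\partial_\beta(H/s_1)\le0$. This derivative solves a linear elliptic equation and is not identically zero. It is negative by the strong maximum principle. ∎

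*Proof of Lemma 3.2.* (1°) The function $\min(tH_\infty,nH)$ is bounded, continuous, zero on the sides of the strip, and harmonic off the slice. By (3.3), its Riesz measure is $dx$. So it equals $\mathcal G[1]$. The two identities follow from (3.1), by comparing coefficients for large $\sigma$ and by differentiating in $\beta$ at $(\log a,0)$.

(2°) The potential $\mathcal G[F]$ is bounded and continuous, since $F$ is bounded and $\mathcal G[1]$ has these properties. It has zero Cauchy data on a boundary interval of the inner region. By Holmgren's theorem, it vanishes in that region. The maximum principle makes it vanish in the outer region too. Hence $F=0$.

(3°) Let $U$ be bounded and harmonic on $\{\sigma<\sigma^*+2\}$, and zero on the sides. Let $\widehat U$ be the bounded harmonic function in the outer region that equals $U$ on the slice and zero on the sides.

By boundary regularity, $|U-\widehat U|\le C\|U\|_\infty S$ on the line $\sigma=\sigma^*+1$. The maximum principle extends this bound to the part of the outer region to the left of that line. Comparing normal derivatives on the slice, we see that the function equal to $U$ inside and $\widehat U$ outside is $\mathcal G[F]$, with $\|F\|_\infty\le C\|U\|_\infty$. The choice $U=e^{k\sigma}s_k$ gives $F_k$.

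Now take $U=\mathcal G(z,\cdot)$, where $z=(\sigma,\beta)$ has large $\sigma$. The construction gives the density on the slice of the harmonic measure $\omega_z$ of the outer region. By (3.1), this density is
$$\sum_k\frac{c_k}{\pi k}e^{-k\sigma}s_k(\beta)F_k.$$
Suppose $\varphi\in L^1(dx)$ annihilates every $F_k$. Then its harmonic extension $\int\varphi\,d\omega_z$ vanishes for large $\sigma$, and hence throughout the connected outer region. Its nontangential boundary values are $\varphi$, so $\varphi=0$. This proves the density. ∎
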